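# Lück approximation in positive characteristic: Gaussian fields and profinite limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a finite complex with virtually special fundamental group and let $K$ be any field. We show that the normalized Betti numbers $b_k(X';K)/[X':X]$ converge as $X'$ runs through the directed set of all finite covers of $X$. Thus upper and lower mod $p$ homology growth coincide, and Lück approximation holds in every characteristic along all cofinal towers. The convergence is uniform in the field and in arbitrary local coefficients. The same holds for virtually poly-free groups, such as the braid groups. The main tool is a local formula for the rank of a sparse linear map, obtained by ordering the blocks of the map according to a Gaussian field.

## Introduction

Let $X$ be a finite connected CW complex with residually finite fundamental group $G$. Lück [Lü1] proved that the rational Betti numbers in a residual tower of finite regular covers, divided by the degrees, converge to the $L^2$-Betti numbers of $X$. Behind this is a statement on ranks of matrices over group rings, which Jaikin-Zapirain [Jai1] extended to complex coefficients. Both proofs use spectral measures, and these are not available over a field $K$ of characteristic $p$. There one has two basic questions, see [Lü2, AOS2].

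(I) *(convergence problem)* Does $b_k(X';K)/[X':X]$ have a limit as the finite cover $X'$ grows, and is this limit independent of the tower?

(II) *(identification problem)* If so, is the limit the dimension of some homology group attached to the universal cover?

Both questions have positive answers for amenable groups [LLS]. Along a tower of regular covers of $p$-power degree the sequence is monotone and hence converges [BLLS], but this does not compare different towers. The limit has also been computed for particular complexes, for example the classifying spaces of right-angled Artin groups [AOS1] and of related groups [FHL], and it is known to vanish in many cases [ABFG].

Avramidi, Okun and Schreve [AOS2] considered the directed set of *all* finite covers. They called the limit superior and the limit inferior over this set the upper and the lower homology growth. For special groups they identified the lower growth with a Betti number over the skew field of [Jai2]; see also [FHL]. This leaves open whether arbitrarily deep covers can have much more homology. To our knowledge this was undecided even for matrices over the group ring of a free group.

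We solve problem (I) over the directed set of all finite covers for every virtually special group. The statement we obtain is stronger than convergence. For each $\varepsilon>0$ there is one finite cover $X_0$ such that
$$\left|\frac{\dim_K H_k(X';\mathcal L)}{[X':X]\,\dim_K\mathcal L}-\beta_k(X;K)\right|\le\varepsilon$$
for every field $K$, every finite cover $X'$ of $X_0$, and every local system $\mathcal L$ on $X'$. If $G$ embeds in a right-angled Artin group, then $\beta_k(X;K)$ is an integer, and the degree of $X_0$ can be taken to be a power of any prescribed prime. We do not settle the convergence along arbitrary residual towers, since these need not pass through the covers $X_0$.

The method is as follows. A positive definite function on a finite quotient of $G$ is the covariance of a Gaussian field. We compute the rank of a matrix by adding its blocks in the order given by this field. If the field varies slowly, then each increment can be computed in a thin slab between two level sets. The slab is still large. However, bending its lower face upwards decreases the increment, and bending its upper face downwards increases it. Either operation closes the slab to a bounded region. The two regions differ by a small Cameron–Martin translation of the field, so the two bounds have almost the same expectation.

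Random orders were used for entropy by Kieffer [Kie]. The role of the slowly varying field is reminiscent of spatial coupling in coding theory [KRU]. Our positive definite functions are those of [Haa, BJS], transferred to finite quotients through homology covers as in [AGŠ].

Sect. 1 fixes notation and constructs the positive definite functions. Sect. 2 contains the local formula for the rank, which involves no groups. In Sect. 3 we derive the approximation theorem for matrices over group rings. Sect. 4 gives the consequences for homology, together with examples and open problems.

## 1. Preliminaries on ranks and positive definite functions

All groups are countable, and $K$ denotes a field.

**1.1. Definitions.** 1) A *$G$-module* is a non-zero finite dimensional left vector space $M$ over some division $K$-algebra $D$, with a $D$-linear right action of $G$. Except in the proof of Theorem 3.4, only $D=K$ will be needed.

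2) For an $a\times b$ matrix $A$ over $K[G]$ we put
$$\operatorname{rk}_M(A):=\frac{\dim_D (M^aA)}{\dim_D M}.$$
If $H\le G$ has finite index and $M=K[H\backslash G]$, we write $\operatorname{rk}_{H\backslash G}(A)$. We say that $A$ is *supported in* $\Sigma\subset G$ if $A=\sum_{s\in\Sigma}A_ss$ with scalar matrices $A_s$.

3) Let $G_0$ be a normal subgroup of finite index. We call $M$ *induced from* $G_0$ if it has a decomposition into subspaces
$$M=\bigoplus_{v\in G/G_0}M_v\qquad\text{with}\qquad M_vg=M_{vg}\quad(g\in G).$$

**1.2. Remarks.** 1) If $H\le G_0$ has finite index and $\mathcal L$ is an $H$-module, then $\mathcal L\otimes_{K[H]}K[G]$ is induced from $G_0$. In particular $K[H\backslash G]$ is.

2) A module induced from $G_0$ is also induced from every larger normal subgroup.

3) Let $M$ be induced from $G_0$, let $N\le G$, and let $Y\subset G/G_0$ be non-empty with $YN=Y$. Then $\bigoplus_{v\in Y}M_v$ is an $N$-module induced from $N\cap G_0$, because $N/(N\cap G_0)$ acts freely on $Y$.

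**1.3. Definition.** A group $G$ has *uniform rank approximation* if, for every finite $\Sigma\subset G$, all $a,b\in\mathbb N$ and every $\varepsilon>0$, there is a normal subgroup $G_0$ of finite index such that
$$|\operatorname{rk}_M(A)-\operatorname{rk}_{M'}(A)|\le\varepsilon$$
for all fields $K$, all $a\times b$ matrices $A$ over $K[G]$ supported in $\Sigma$, and all $G$-modules $M,M'$ induced from $G_0$.

**1.4. Notation.** For such a group the numbers $\operatorname{rk}_{H\backslash G}(A)$ form a Cauchy net on the set of subgroups of finite index, directed by reverse inclusion. We denote the limit by $\widehat{\operatorname{rk}}(A)$. With $G_0$ as in 1.3 we then have
$$|\operatorname{rk}_M(A)-\widehat{\operatorname{rk}}(A)|\le\varepsilon\qquad\text{for all $M$ induced from $G_0$.}$$

Positive definite functions will always be real valued and equal to $1$ at the identity $e$.

**1.5. Definition.** Let $\mathcal N$ be a non-empty family of normal subgroups of finite index in $G$ which is closed under finite intersections and has trivial intersection. We call $G$ *$\mathcal N$-Haagerup* if, for every finite $\Theta\subset G$ and every $\eta>0$, there is a function $f:G\to\mathbb R$ such that

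- $f>1-\eta$ on $\Theta$, and $f$ vanishes at infinity;
- $f$ is a pointwise limit of positive definite functions, each of which factors through $G/L$ for some $L\in\mathcal N$.

We call $G$ *profinitely Haagerup* if this holds for some $\mathcal N$.

**1.6. Remarks.** 1) Finite groups are profinitely Haagerup, with $f=1$.

2) If $G$ is $\mathcal N$-Haagerup and $H\le G$, then $H$ has the same property for the family $\{H\cap L\mid L\in\mathcal N\}$.

The right-angled Artin group $R$ of a finite graph has the vertices as generators, and adjacent vertices commute. Its lower central series $(\gamma_cR)$ has trivial intersection, and the quotients $R/\gamma_cR$ are torsion-free [DK]. Finitely generated torsion-free nilpotent groups are residually finite $\ell$-groups for every prime $\ell$ [Gru]. Hence the family $\mathcal N_\ell$ of normal subgroups of $\ell$-power index in $R$ has trivial intersection.

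**1.7. Proposition.** *Every right-angled Artin group $R$ is $\mathcal N_\ell$-Haagerup for every prime $\ell$.*

*Proof.* For a generator $s$ let $C_s$ be the subgroup generated by the neighbours of $s$. The hyperplanes of the standard CAT(0) cube complex of $R$ are indexed by the $R$-set
$$\mathcal W=\bigsqcup_s R/C_s,$$
where the edge $(g,gs)$ is dual to $gC_s$. The assignment $s\mapsto(\delta_{C_s},s)$ respects the commutation relations. It therefore defines a homomorphism
$$R\to\mathbb F_\ell[\mathcal W]\rtimes R,\qquad g\mapsto(c(g),g).$$
The vector $c(g)$ counts, with signs, the hyperplanes crossed by an edge path from $e$ to $g$. A geodesic edge path crosses no hyperplane twice [Sag]. So the support of $c(g)$ has exactly $|g|$ elements, where $|g|$ is the word length.

For $L\in\mathcal N_\ell$ put $\mathcal W_L=\bigsqcup_sR/LC_s$, and let $c_L(g)$ be the image of $c(g)$ in $\mathbb F_\ell[\mathcal W_L]$. Fix $0<q<1$ and define
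$$f_L(g):=q^{\#\operatorname{supp}c_L(g)}.$$
This function factors through a subgroup of the finite $\ell$-group $\mathbb F_\ell[\mathcal W_L]\rtimes R/L$. It is positive definite, since
$$f_L(g^{-1}h)=\prod_{w\in\mathcal W_L}\Bigl(q+(1-q)\,\mathbf 1\bigl[c_L(g)_w=c_L(h)_w\bigr]\Bigr)$$
is a product of positive semidefinite kernels.

Next we show that every $g\notin C_s$ lies outside $LC_s$ for some $L\in\mathcal N_\ell$. Let $\rho:R\to C_s$ be the retraction which kills the other generators. Choose $L'\in\mathcal N_\ell$ not containing $g^{-1}\rho(g)$, and put $L=L'\cap\rho^{-1}(L')\in\mathcal N_\ell$. If we had $g=xy$ with $x\in L$ and $y\in C_s$, then $g^{-1}\rho(g)=y^{-1}x^{-1}\rho(x)y$ would lie in $L'$.

It follows that each finite subset of $\mathcal W$ injects into $\mathcal W_L$ for all sufficiently small $L$. Thus $f(g)=q^{|g|}$ is a pointwise limit of functions $f_L$. It vanishes at infinity, and it is as close to $1$ on $\Theta$ as we wish if $q$ is close to $1$. ∎

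## 2. Gaussian localization of the rank

In this section all vector spaces are finite dimensional over a fixed division ring.

**2.1. Definitions.** 1) A *pattern of degree $d$* is a finite set $V$ together with subsets $U_w\subset V$ ($w\in V$) such that $w\in U_w$, $|U_w|\le d$, and each point lies in $U_w$ for at most $d$ indices $w$. Two points are *neighbours* if some $U_w$ contains both. Each point has at most $d^2$ neighbours. Connectedness of subsets of $V$ will refer to this relation.

2) An *operator of width $m$* on the pattern is a linear map
$$T:\bigoplus_{w\in V}E_w\to\bigoplus_{x\in V}F_x$$
with $\dim E_w\le m$ and $T(E_w)\subset\bigoplus_{x\in U_w}F_x$ for all $w$.

**2.2. Notations.** For $W,C\subset V$ we write $E_W$ and $F_C$ for the corresponding partial sums, and $T_{W,C}:E_W\to F_C$ for the corresponding block of $T$. For $S,P\subset V$ we put
$$S^\circ:=\{w\mid U_w\subset S\},\qquad r(S,P):=\operatorname{rank}T_{S^\circ,\,V\setminus P}.$$
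For $v\notin S$ we define the increment
$$\Delta_v(S,P):=r(S\cup\{v\},P)-r(S,P).$$

**2.3. Lemma.** *Let $v\notin S$.*

*1) We have $0\le\Delta_v(S,P)\le dm$.*

*2) If $P\subset P'$, then $\Delta_v(S,P')\le\Delta_v(S,P)$.*

*3) If $S'\subset S$ and $S\setminus S'$ contains no neighbour of $v$, then $\Delta_v(S,P)\le\Delta_v(S',P)$.*

*4) Suppose also that $v\notin P$. Let $C$ be the connected component of $v$ in $(S\setminus P)\cup\{v\}$, and put*
$$W_0=\{w\in S^\circ\mid U_w\cap C\neq\emptyset\},\qquad W_1=\{w\in(S\cup\{v\})^\circ\mid U_w\cap C\ne\emptyset\}.$$
*Then*
$$\Delta_v(S,P)=\operatorname{rank}T_{W_1,C}-\operatorname{rank}T_{W_0,C}.$$

*Proof.* Let $Y$ be the sum of the spaces $T(E_w)$ with $v\in U_w\subset S\cup\{v\}$, and put $Z=T(E_{S^\circ})+F_P$. Then
$$\Delta_v(S,P)=\dim(Y+Z)-\dim Z=\dim Y-\dim(Y\cap Z).$$
The space $Y$ has dimension at most $dm$ and depends only on which neighbours of $v$ lie in $S$. The space $Z$ increases with $S$ and with $P$. This proves 1), 2) and 3).

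For 4), let $C'$ be the complement of $C$ in $(S\setminus P)\cup\{v\}$. In both $r(S,P)$ and $r(S\cup\{v\},P)$ only the target coordinates in $C\cup C'$ contribute. No $U_w$ meets both $C$ and $C'$. Hence each of the two ranks is the sum of a contribution from $C$ and a contribution from $C'$. The latter is the same in both cases, because a set $U_w$ which meets $C'$ does not contain $v$. ∎

**2.4. Notations.** Let $0<\eta\le1$. Let $\varphi$ be a real positive semidefinite kernel on $V$ such that
$$\varphi(x,x)=1,\qquad \varphi(x,y)<1\ \text{ for }x\ne y,\qquad \varphi(x,y)\ge1-\eta\ \text{ for neighbours }x,y.$$
Let $\xi=(\xi_x)_{x\in V}$ be the centered Gaussian field with covariance $\varphi$. Its values are almost surely distinct. We put $\delta:=\eta^{1/4}$ and define, for $v\in V$,
$$\begin{aligned}
S_v(\xi)&:=\{x\mid \xi_x<\xi_v\},\\
P_v^+(\xi)&:=\{x\mid \xi_x<\xi_v-\delta\,(2\varphi(v,x)-1)\},\\
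\Lambda_v(\xi)&:=\Delta_v\bigl(S_v(\xi),P_v^+(\xi)\bigr).
\end{aligned}$$
The point $v$ belongs to neither set, and
$$S_v\setminus P_v^+\subset\{x\mid\varphi(v,x)>1/2\}.\tag{1}$$
By part 4) of Lemma 2.3, $\Lambda_v$ therefore involves only the part of $T$ whose targets are strongly correlated with $v$. The next theorem says that these local quantities determine the rank.

**2.5. Theorem.** *For every operator $T$ of width $m$ on a pattern of degree $d$ we have*
$$0\le\operatorname{rank}T-\sum_{v\in V}\mathbb E[\Lambda_v]\le4d^3\,\eta^{1/4}\,m\,|V|.$$

*Proof.* Put
$$P_v:=\{x\mid\xi_x<\xi_v-\delta\},\qquad I_v:=\Delta_v(S_v,P_v).$$
We first compare the rank with $\sum_vI_v$, and then $I_v$ with $\Lambda_v$.

a) Adding the points in increasing order of $\xi$ gives a telescoping sum. Together with part 2) of Lemma 2.3 this yields
$$\operatorname{rank}T=\sum_v\Delta_v(S_v,\emptyset)\ge\sum_vI_v .$$
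For the opposite estimate let $u$ be uniformly distributed in $[0,\delta)$ and independent of $\xi$. For $k\in\mathbb Z$ put
$$V_k=\{x\mid\xi_x<u+k\delta\},\qquad Y_k=V_{k+1}\setminus V_k.$$
If $v\in Y_k$, then $P_v\subset V_k$. Since $r(V_k,V_k)=0$, we obtain
$$\sum_{v\in Y_k}I_v\ \ge\ \sum_{v\in Y_k}\Delta_v(S_v,V_k)\ =\ r(V_{k+1},V_k)\ \ge\ \dim T(E_{Y_k^\circ}).$$
The last step holds because $T(E_{Y_k^\circ})\subset F_{Y_k}$. With $W=\bigcup_kY_k^\circ$, summation over $k$ gives
$$\sum_vI_v\ge\dim T(E_W)\ge\operatorname{rank}T-m\,|V\setminus W|.$$
If $w\notin W$, then the grid $u+\delta\mathbb Z$ separates $\xi_w$ from $\xi_x$ for some $x\in U_w$. This has probability at most
$$\sum_{x\in U_w}\frac{\mathbb E|\xi_x-\xi_w|}{\delta}\le\frac{d\sqrt{2\eta}}{\delta}=\sqrt2\,d\,\delta .$$
Thus
$$0\le\operatorname{rank}T-\sum_v\mathbb E[I_v]\le\sqrt2\,d\,\delta\,m|V|.\tag{2}$$

b) Fix $v$ and put $\psi(x)=1-\varphi(v,x)\ge0$. Then
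$$P_v^+=\{x\mid \xi_x-\xi_v<-\delta+2\delta\psi(x)\}\supset P_v,$$
and hence $\Lambda_v\le I_v$. For an upper bound consider
$$S_v^-:=\{x\mid\xi_x-\xi_v<-2\delta\psi(x)\}\subset S_v .$$
Let $x\ne v$ be a neighbour of $v$. The variable $\xi_x-\xi_v$ is centered Gaussian with variance $2\psi(x)$, where $0<\psi(x)\le1$. Therefore
$$\mathbb P[x\in S_v\setminus S_v^-]\le\frac{2\delta\psi(x)}{\sqrt{4\pi\psi(x)}}\le\delta .$$
By parts 1) and 3) of Lemma 2.3 it follows that
$$\mathbb E[\Lambda_v]\le\mathbb E[I_v]\le\mathbb E[\Delta_v(S_v^-,P_v)]+d^3\delta m.\tag{3}$$

c) Define the translated field $\xi'_x:=\xi_x-2\delta\varphi(v,x)$. Then
$$\xi'_x-\xi'_v=\xi_x-\xi_v+2\delta\psi(x).$$
This shows that $S_v(\xi')=S_v^-(\xi)$ and $P_v^+(\xi')=P_v(\xi)$, so that
$$\Delta_v(S_v^-,P_v)=\Lambda_v(\xi').$$
The translation vector is the covariance of $\xi$ with $-2\delta\xi_v$. The finite dimensional Cameron–Martin formula thus gives
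$$\mathbb E[\Lambda_v(\xi')]=\mathbb E\bigl[\Lambda_v(\xi)\,e^{-2\delta\xi_v-2\delta^2}\bigr].$$
Since $0\le\Lambda_v\le dm$ and $\xi_v$ is a standard Gaussian variable,
$$\mathbb E[\Lambda_v(\xi')]-\mathbb E[\Lambda_v(\xi)]\le dm\;\mathbb E\bigl[(e^{-2\delta\xi_v-2\delta^2}-1)_+\bigr]=dm\;\mathbb P[|\xi_v|\le\delta]\le d\,\delta m.\tag{4}$$

Combining (2), (3) and (4), the difference in the theorem lies between $0$ and $(\sqrt2\,d+d^3+d)\,\delta m|V|$. This is at most $4d^3\delta m|V|$. ∎

**2.6. Remark.** The error is proportional to $m$, and the random sets in 2.4 do not depend on $T$. This is what will allow us to treat all covers of a given cover at once: passing to a further cover enlarges the blocks but leaves the pattern unchanged.

## 3. Approximation of ranks over group rings

We apply Theorem 2.5 to finite quotients of a group. It costs nothing to do this relative to a normal subgroup.

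**3.1. Proposition.** *Let $N$ be a normal subgroup of $G$ such that $\bar G=G/N$ is $\mathcal N$-Haagerup. Let a finite set $\Sigma\subset G$, numbers $a,b\in\mathbb N$, and $\varepsilon>0$ be given. Then there are $L\in\mathcal N$ and real numbers $c_1,\dots,c_n$ with the following property.*

*To every $a\times b$ matrix $A$ over $K[G]$ supported in $\Sigma$ one can assign matrices $A_1,\dots,A_n$ over $K[N]$ such that, with $V=\bar G/L$,*
$$\Bigl|\operatorname{rk}_M(A)-\frac1{|V|}\sum_{v\in V}\sum_{j=1}^nc_j\operatorname{rk}_{M_v}(A_j)\Bigr|\le\varepsilon$$
*for every $G$-module $M=\bigoplus_{v\in V}M_v$ induced from the kernel of $G\to V$. The subgroup $L$, the numbers $c_j$, the sizes of the $A_j$, and a finite subset of $N$ supporting all $A_j$ can be chosen independently of $K$ and $A$.*

*Proof.* We may assume $e\in\Sigma$. Let $\bar\Sigma$ be the image of $\Sigma$ in $\bar G$, and put $d=|\bar\Sigma|$ and $\Theta=\bar\Sigma^{-1}\bar\Sigma$. Choose $0<\eta\le1$ with $4d^3a\,\eta^{1/4}\le\varepsilon$.

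Take $f$ as in Definition 1.5 with $f>1-\eta/2$ on $\Theta$. The set
$$B:=\{g\in\bar G\mid f(g)\ge1/2\}$$
is finite and contains $e$. Choose a positive definite function $f'$, factoring through $V=\bar G/L$ with $L\in\mathcal N$, such that
$$f'>1-\eta/2\ \text{ on }\Theta,\qquad f'<1/2\ \text{ on }B\Theta\setminus B .$$
After shrinking $L$ we may assume that $B\Theta$ injects into $V$.

The sets $U_w=w\bar\Sigma$ form a pattern of degree $d$ on $V$, in which the neighbours of $x$ lie in $x\Theta$. The kernel
$$\varphi(x,y):=(1-\eta/2)\,f'(x^{-1}y)+(\eta/2)\,\mathbf 1[x=y]$$
satisfies the assumptions of 2.4. Put $E_v=M_v^a$ and $F_v=M_v^b$, and let $\mu$ be the common dimension of the $M_v$. Right multiplication by $A$ is then an operator $T$ of width $a\mu$ on this pattern. Theorem 2.5 gives
$$\Bigl|\operatorname{rk}_M(A)-\frac1{\mu|V|}\sum_v\mathbb E[\Lambda_v]\Bigr|\le\varepsilon.\tag{5}$$

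A path of neighbours which starts at $v$ and leaves $vB$ must pass through a point $vg$ with $g\in B\Theta\setminus B$. Such a point is different from $v$ and satisfies $\varphi(v,vg)<1/2$. By (1), the component of $v$ in $(S_v\setminus P_v^+)\cup\{v\}$ is therefore contained in $vB$. Part 4) of Lemma 2.3 now gives
$$\Lambda_v=\operatorname{rank}T_{vW_1,vC}-\operatorname{rank}T_{vW_0,vC}$$
with random sets $C\subset B$ and $W_0,W_1\subset B\bar\Sigma^{-1}\subset B\Theta$. These sets are defined in terms of the pattern and the Gaussian field alone. Their joint law does not depend on $v$, because the pattern and $\varphi$ are invariant under left translations. Hence there are real numbers $c_{W,C}$, independent of $v$, $K$, $A$ and $M$, with
$$\mathbb E[\Lambda_v]=\sum_{W,C}c_{W,C}\operatorname{rank}T_{vW,vC}.\tag{6}$$
The sum runs over the non-empty sets $W\subset B\bar\Sigma^{-1}$ and $C\subset B$.

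It remains to identify these blocks. Choose a lift $\tilde g\in G$ of each $g\in B\Theta$, and identify $M_v$ with $M_{vg}$ through right multiplication by $\tilde g$. Let $g\in W$, $h\in C$ and $s\in\Sigma$. Since $g\bar s$ and $h$ lie in $B\Theta$, we have $vg\bar s=vh$ in $V$ exactly if $g\bar s=h$ in $\bar G$. So $T_{vW,vC}$ becomes right multiplication by the matrix $A_{W,C}$ with blocks
$$(A_{W,C})_{g,h}=\sum_{s\in\Sigma,\ g\bar s=h}A_s\,\tilde g\,s\,\tilde h^{-1}.$$
This is a matrix over $K[N]$. Its size and the group elements occurring in it do not depend on $K$ or $A$, and
$$\operatorname{rank}T_{vW,vC}=\mu\,\operatorname{rk}_{M_v}(A_{W,C}).$$
Inserting this and (6) into (5) proves the assertion. ∎

**3.2. Theorem.** *1) If $G$ is $\mathcal N$-Haagerup, then $G$ has uniform rank approximation, and the subgroups $G_0$ in Definition 1.3 can be chosen in $\mathcal N$.*

*2) Let $N$ be a normal subgroup of $G$ such that $N$ has uniform rank approximation and $G/N$ is profinitely Haagerup. Assume that every subgroup of finite index in $N$ contains $N\cap G_1$ for some subgroup $G_1$ of finite index in $G$. Then $G$ has uniform rank approximation.*

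*Proof.* 1) Apply Proposition 3.1 with $N$ trivial and with $\varepsilon/2$. The $A_j$ are then scalar matrices, and $\operatorname{rk}_{M_v}(A_j)$ is their rank over $K$. So for all $M$ induced from $G_0=L$, the number $\operatorname{rk}_M(A)$ lies within $\varepsilon/2$ of $\sum_jc_j\operatorname{rank}A_j$.

2) Apply Proposition 3.1 with $\varepsilon/3$. Choose $\varepsilon'>0$ with $\varepsilon'\sum_j|c_j|\le\varepsilon/3$. Take a normal subgroup $N_0$ of finite index in $N$ which satisfies Definition 1.3 for $\varepsilon'$ and for the sizes and supports of all $A_j$. By assumption there is a normal subgroup $G_0$ of finite index in $G$ which lies in the kernel of $G\to V$ and satisfies $N\cap G_0\subset N_0$.

Let $M$ and $M'$ be induced from $G_0$. By Remarks 1.2, they are induced from the kernel of $G\to V$, and all the summands $M_v$ and $M'_v$ ($v\in V$) are $N$-modules induced from $N_0$. Hence
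$$|\operatorname{rk}_{M_v}(A_j)-\operatorname{rk}_{M'_v}(A_j)|\le\varepsilon'\qquad\text{for all $v$ and $j$,}$$
and so $|\operatorname{rk}_M(A)-\operatorname{rk}_{M'}(A)|\le\varepsilon$. ∎

We call a group *virtually special* if it has a subgroup of finite index which embeds in a right-angled Artin group, cf. [HW1]. We call it *poly-free* if it has a finite subnormal series whose quotients are finitely generated free groups.

**3.3. Corollary.** *All virtually special groups and all virtually poly-free groups have uniform rank approximation.*

*Proof.* Subgroups of right-angled Artin groups are covered by Proposition 1.7, Remarks 1.6 and part 1) of Theorem 3.2. Part 2), applied with a finite quotient, shows that the property passes from a normal subgroup of finite index to the whole group. Both classes in question, subgroups of right-angled Artin groups and poly-free groups, are closed under passing to subgroups of finite index. So it only remains to treat poly-free groups.

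We use induction on the length of the series. Write $G=N\rtimes F$ with $F$ free of finite rank and $N$ poly-free of smaller length. The group $F$ is a right-angled Artin group. Since $N$ is finitely generated, each subgro$up$ of finite index in $N$ contains a characteristic subgroup $N_1$ of finite index. Then $G_1=N_1\rtimes F$ has finite index in $G$ and meets $N$ in $N_1$. Thus part 2) of Theorem 3.2 applies. ∎

We now turn to problem (II). Let $G$ be a subgroup of a right-angled Artin group $R$, and put $G(c)=G/(G\cap\gamma_cR)$. This group is finitely generated, torsion-free and nilpotent. Hence $K[G(c)]$ is a Noetherian domain and has a skew field of fractions $D_c$.

**3.4. Theorem.** *Let $G$ be a subgroup of a right-angled Artin group and let $\ell$ be a prime.*

*1) The subgroups $G_0$ in Definition 1.3 can be chosen of $\ell$-power index.*

*2) For every matrix $A$ over $K[G]$ we have $\widehat{\operatorname{rk}}(A)=\operatorname{rank}_{D_c}(A)$ for all large $c$. In particular, $\widehat{\operatorname{rk}}(A)$ is an integer.*

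*Proof.* By Proposition 1.7, Remarks 1.6 and Theorem 3.2, we can take $G_0=G\cap L$ with $L\in\mathcal N_\ell$. This proves 1).

Since $R/L$ is nilpotent, $G_0$ contains $G\cap\gamma_cR$ for all large $c$. For such $c$ let $D\subset D_c$ be the skew field of fractions of $K[G_0/(G\cap\gamma_cR)]$. Let $g_v$ ($v\in G/G_0$) be coset representatives. Clearing denominators shows that the sum $\sum_vDg_v$ is direct. It is a subring of $D_c$, because the $g_v$ normalize $D$. Being a domain of finite dimension over $D$, it is a skew field, and hence it equals $D_c$.

Thus $M=D_c$, regarded as a vector space over $D$, is a $G$-module induced from $G_0$. Moreover
$$\operatorname{rk}_M(A)=\frac{\dim_D(D_c^aA)}{\dim_DD_c}=\operatorname{rank}_{D_c}(A).$$
By 1.4 these integers converge to $\widehat{\operatorname{rk}}(A)$ as $c\to\infty$, so they are eventually equal to it. ∎

## 4. Homology growth

Let $X$ be a finite connected CW complex with fundamental group $G$ and with $n_k$ cells of dimension $k$. We regard the boundary maps of its universal cover as $n_k\times n_{k-1}$ matrices $\partial_k$ over $\mathbb Z[G]$. Their images over $K[G]$ are denoted by $\partial_k^K$. All covers are connected.

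**4.1. Definition.** If $G$ has uniform rank approximation, we put
$$\beta_k(X;K):=n_k-\widehat{\operatorname{rk}}(\partial_k^K)-\widehat{\operatorname{rk}}(\partial^K_{k+1}).$$

**4.2. Theorem.** *Assume that $G$ is virtually special or virtually poly-free or, more generally, has uniform rank approximation. Then for every $\varepsilon>0$ there is a finite regular cover $X_0\to X$ such that*
$$\left|\frac{\dim_KH_k(X';\mathcal L)}{[X':X]\,\dim_K\mathcal L}-\beta_k(X;K)\right|\le\varepsilon$$
*for all $k$, all fields $K$, all finite covers $X'\to X_0$, and all local systems $\mathcal L$ of non-zero finite dimensional $K$-vector spaces on $X'$.*

*If $G$ embeds in a right-angled Artin group, then $\beta_k(X;K)$ is an integer, and the degree of $X_0$ can be chosen to be a power of any given prime.*

*Proof.* Choose $G_0$ as in Definition 1.3 for $\varepsilon/2$ and for the sizes and supports of all $\partial_k$. Let $X_0$ be the corresponding cover. For $H=\pi_1X'\le G_0$, the module $M=\mathcal L\otimes_{K[H]}K[G]$ is induced from $G_0$ and has dimension $[X':X]\dim_K\mathcal L$.

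The cellular chain complex of $X'$ with coefficients in $\mathcal L$ consists of the spaces $M^{n_k}$, with differentials given by the $\partial_k^K$. Hence
$$\frac{\dim_KH_k(X';\mathcal L)}{\dim_KM}=n_k-\operatorname{rk}_M(\partial_k^K)-\operatorname{rk}_M(\partial_{k+1}^K),$$
and the estimate follows from 1.4. The last assertion follows from Theorem 3.4. ∎

**4.3. Corollary.** *Under the assumption of Theorem 4.2 the following hold.*

*1) The upper and the lower homology growth of $X$ over $K$ are both equal to $\beta_k(X;K)$. In particular, $b_k(X_n;K)/[X_n:X]$ tends to this number whenever each finite cover of $X$ is covered by $X_n$ for all large $n$.*

*2) If $d(\cdot)$ denotes the minimal number of generators, then $d(H_k(X';\mathbb Z))/[X':X]$ converges over the directed set of finite covers.*

*Proof.* Part 1) is the case of trivial coefficients. For 2), recall that a finitely generated abelian group $Y$ has $d(Y)=\max_p\dim(Y\otimes\mathbb F_p)$. Since the cycles form a direct summand of the chains, we obtain with $H=\pi_1X'$
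$$\frac{d(H_k(X';\mathbb Z))}{[X':X]}=n_k-\operatorname{rk}_{H\backslash G}(\partial_k^{\mathbb Q})-\min_p\operatorname{rk}_{H\backslash G}(\partial_{k+1}^{\mathbb F_p}).$$
The ranks converge uniformly in $p$, so the right hand side converges. ∎

**4.4. Examples.** 1) Finitely generated Coxeter groups [HW2] and cubulated hyperbolic groups [Ago] are virtually special. The latter include the fundamental groups of closed hyperbolic 3-manifolds. Theorem 4.2 applies to every finite complex with such a fundamental group, aspherical or not.

2) Let $G=\pi_1X$ embed in a right-angled Artin group; for instance, let $G$ be free. The derived $\ell$-series $G_1=G$, $G_{n+1}=[G_n,G_n]G_n^\ell$ eventually enters every normal subgroup of $\ell$-power index. So the normalized mod $p$ Betti numbers converge along this tower also for $\ell\ne p$, where the monotonicity of [BLLS] is not available. The limit is the same integer for all $\ell$.

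3) The braid groups and $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ are virtually poly-free. The last group shows that the Haagerup property is not necessary for the conclusion.

**4.5. Example: box spaces.** Let $G$ be finitely generated and let $(G_n)$ be a decreasing chain of normal subgroups of finite index with trivial intersection. Suppose that there are coarse embeddings $\Phi_n$ of the Cayley graphs of $G/G_n$ into Hilbert space, with common control functions. Following [Roe], put
$$f_{n,t}(g)=\frac1{[G:G_n]}\sum_{x\in G/G_n}\exp\bigl(-t\|\Phi_n(x)-\Phi_n(xg)\|^2\bigr)\qquad(t>0).$$
These functions are positive definite. For fixed $t$ every pointwise limit point vanishes at infinity, and $f_{n,t}(g)\to1$ as $t\to0$, uniformly in $n$. Thus $G$ is $\{G_n\}$-Haagerup. By Theorem 3.2, the numbers $\operatorname{rk}_{G_n\backslash G}(A)$ converge to $\widehat{\operatorname{rk}}(A)$ for every matrix $A$ over $K[G]$. So Lück approximation holds over every field along all coarsely embeddable box spaces, with a limit independent of the box space.

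**4.6. Open Problems.** 1) Our results do not cover an arbitrary residual chain $(G_n)$, even in a free group. They do show that $\operatorname{rk}_{(G_n\cap G_0)\backslash G}(A)$ lies within $\varepsilon$ of $\widehat{\operatorname{rk}}(A)$ for all $n$. For the groups considered here, the remaining question is therefore whether intersecting a residual chain with one fixed normal subgroup of finite index can change its asymptotic ranks.

2) An infinite group with property (T) is not profinitely Haagerup, and it has no infinite quotient with this property. We do not know whether $SL_3(\mathbb Z)$ has uniform rank approximation.
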